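\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\sA}{{\mathscr A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
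\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Pos}{\mathrm{Pos}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator*{\holim}{holim}

\title[Deformations and stability conditions]{Generalised deformations and stability conditions on hyperk\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Bridgeland stability condition on a projective hyperk\"ahler variety $Y$ has semistable objects in the class of each point and of each line bundle, and that its central charge determines a point of the tube domain over the positive cone of $Y$. Nothing is assumed about the deformation type of $Y$, or about the connected component of the stability condition. We also show that every Fourier--Mukai partner of $Y$ admits a generically finite rational map to a moduli space of semistable objects on $Y$. For K3 surfaces these statements follow from work of Mukai, Orlov, Bridgeland and Ouchi. Our proofs use gerby and noncommutative deformations of $Y$ whose generic fibres carry almost no sheaves.
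\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Much of what is known about the autoequivalences of a K3 surface comes from their action on the space of stability conditions. Bridgeland \cite{Bri08} showed that the central charge makes one component of this space a covering of a period domain. This domain is cut out by two conditions: the central charge is positive and correctly oriented, and it does not vanish on any spherical class. The monodromy around the deleted hyperplanes is given by squares of spherical twists, that is, by $\bbP^1$-twists. Ouchi \cite{Ouc26} recently proved that all components are translates of Bridgeland's, so the two conditions hold for every stability condition. Closely related is the theorem of Mukai and Orlov \cite{Orl97} that every Fourier--Mukai partner of a K3 surface is a moduli space of stable sheaves on it.

One would like a similar picture for a hyperk\"ahler variety $Y$ of dimension $2n$. The twists have been available for some time: Huybrechts and Thomas \cite{HT06} attached one to every $\bbP^n$-object, for instance to every line bundle, and Addington \cite{Add16} extended this to $\bbP$-functors. Stability conditions were constructed only recently, by Li \cite{Li26}. They lie in a distinguished component, have proper moduli spaces \cite{LLL26}, and satisfy the full support property \cite{Che26}. To study $\Aut(\cD^b(Y))$, however, one needs statements about \emph{all} stability conditions, since an autoequivalence is not known to preserve the distinguished component. On a K3 surface such statements rest on Mukai's lemma and on the formula $\dim\Ext^1(E,E)=v(E)^2+2$ for a stable object $E$. Neither is available when $n>1$.

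In this paper we prove, in every dimension, that an arbitrary stability condition is positive and avoids the hyperplanes of points, of line bundles, and of their Fourier--Mukai transforms. We write $\Stab(Y)$ for the space of all numerical stability conditions with the full support property, and $\Pos(Y)\subset\NS(Y)_\bbR$ for the positive cone of the Beauville--Bogomolov form $q$.

\begin{thm}[See Theorem \ref{thm:semistable} and Theorem \ref{thm:positive}]
\label{thm:intro}
Let $Y$ be a projective hyperk\"ahler variety. Let $E\in\cD^b(Y)$ be a skyscraper sheaf, a line bundle, or the image of one of these under an equivalence $\cD^b(X)\to\cD^b(Y)$.
\begin{enumerate}
\item For every $\sigma\in\Stab(Y)$ there is a $\sigma$-semistable object with the same class as $E$ in the Grothendieck group $K_0(Y)$.
\item The function $\sigma\mapsto Z_\sigma(E)$ vanishes nowhere on $\Stab(Y)$, and it has a holomorphic logarithm.
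\item Define $B_\sigma+i\omega_\sigma\in\NS(Y)_\bbC$ by $(B_\sigma+i\omega_\sigma)\cdot\gamma=-Z_\sigma(\gamma)/Z_\sigma(\pt)$ for all curve classes $\gamma$. Then $\sigma\mapsto B_\sigma+i\omega_\sigma$ is a holomorphic submersion
\[
\Stab(Y)\longrightarrow \NS(Y)_\bbR+i\,\Pos(Y).
\]
\end{enumerate}
\end{thm}

If $E$ is a line bundle, then (2) says that the hyperplane of the $\bbP^n$-object $E$ is missing from the space of central charges, and that a loop which winds around it never lifts to a closed loop in $\Stab(Y)$. This is what one expects if the monodromy is the $\bbP$-twist. It also gives an explicit volume at which the standard central charge cannot come from a stability condition, see Example \ref{exa:volume}. We are not aware of a proof of any part of Theorem \ref{thm:intro} for any $Y$ with $n>1$, even on the distinguished component.

The objects in (1) can be chosen in a family, which gives a weak form of the Mukai--Orlov theorem in all dimensions.

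\begin{thm}[See Theorem \ref{thm:partner}]
\label{thm:intro2}
Let $\Phi:\cD^b(X)\to\cD^b(Y)$ be an equivalence, with $Y$ hyperk\"ahler, and let $\sigma\in\Stab(Y)$ be a stability condition which admits moduli spaces. Then there is a family of $\sigma$-semistable objects $G_x$ over a dense open subset of $X$, with $[G_x]=[\Phi(\cO_x)]$ in $K_0(Y)$. The induced rational map from $X$ to the moduli space is generically finite onto its image.
\end{thm}

The proofs start from an observation of Huybrechts and Thomas \cite{HT06}, extended to $\bbP$-functors by Meachan and Raedschelders \cite{MR19}. On the total space of a suitable deformation of $Y$, a $\bbP$-twist comes from a spherical twist supported on the special fibre, and so it is invisible on the generic fibre. This suggests that the difference between any two t-structures should be invisible there too, provided that the deformation is general enough. Geometric deformations do not suffice, because points and the structure sheaf both survive along all of them. As in \cite{MR19}, we therefore use all of $\HH^2(Y)$. We construct a gerby deformation along which only points survive, and a noncommutative one along which only $\cO_Y$ survives (\S\ref{sec:two}). A version of Langton's algorithm \cite{Lan75} then modifies the surviving object along the special fibre until its restriction lies in any prescribed noetherian heart (\S\ref{sec:formal}). Positivity and Theorem \ref{thm:intro2} come from applying the same algorithm to Fourier--Mukai kernels (\S\ref{sec:kernels}).

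Several ingredients have precedents. Langton's algorithm was adapted to t-structures on algebraic families in \cite{AP06,BLMNPS}, and deformations of t-structures are studied in \cite{GLV}. Passing to the generic fibre of a formal twistor family, in order to get rid of sheaves, is an idea of Huybrechts, Macr\`i and Stellari \cite{HMS09}. Lemma \ref{lem:numerics} is a variant of the analysis by Markman \cite{Mar24} and Beckmann \cite{Bec25} of Mukai vectors killed by a hyperplane in $\HH^2$. We do not compute $\Aut(\cD^b(Y))$; see \S\ref{sec:remarks} for what is still missing.

\subsection*{Conventions}
Varieties are smooth and projective over $\bbC$, all functors are derived, and we identify algebraic and analytic coherent sheaves. A hyperk\"ahler variety $Y$ is simply connected, of dimension $2n$, with $\rH^{2,0}(Y)$ spanned by a symplectic form $\eta$. We write $v(F)=\ch(F)\sqrt{\td}$ for the Mukai vector, and we use the Chern character to evaluate central charges on algebraic cohomology classes. Stability conditions $\sigma=(Z,\cP)$ satisfy the support property with respect to the numerical Grothendieck group $K_{\mathrm{num}}$, so that $\sigma\mapsto Z$ is a local isomorphism $\Stab(Y)\to\Hom(K_{\mathrm{num}}(Y),\bbC)$ by \cite{Bri07}.

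\section{Formal deformations and t-structures}
\label{sec:formal}

In this section $W$ is any smooth projective variety. We set $R=\bbC[[t]]$ and $K=\bbC((t))$.

\subsection{Deformations and obstruction classes}

By a \emph{deformation} of $W$ we mean a DQ-algebroid $\sA$ on the complex manifold $W$, in the sense of Kashiwara and Schapira \cite{KS12}, together with an identification $\sA/t\simeq\cO_W$. Locally $\sA$ is $\cO_W[[t]]$ with a possibly noncommutative product, and the gluing may be twisted by a gerbe. Let $\cD(\sA)$ be the derived category of all $\sA$-modules, and $\cD^b(\sA)$ the subcategory of objects with bounded coherent cohomology. The functor $j^*=\cO_W\otimes_\sA-$ has a conservative right adjoint $j_*$, and there are triangles
\begin{equation}
\label{eq:triangles}
\cE\xrightarrow{t}\cE\to j_*j^*\cE
\qquad\text{and}\qquad
G[1]\to j^*j_*G\to G
\end{equation}
ending in the unit and the counit. We use the following known facts.

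\begin{enumerate}
\item[(D1)] Coherent $\sA$-modules are noetherian and satisfy Nakayama's lemma. For $\cE,\cF\in\cD^b(\sA)$ the $R$-modules $\Ext^i(\cE,\cF)$ are finitely generated \cite[\S1.2, \S3.2]{KS12}. By \eqref{eq:triangles} they fit into exact sequences
\begin{equation}
\label{eq:uct}
0\to\Ext^i(\cE,\cF)/t\to\Ext^i(j^*\cE,j^*\cF)\to\ker\big(t\,|\,\Ext^{i+1}(\cE,\cF)\big)\to0 .
\end{equation}
\item[(D2)] Call $\cE\in\cD(\sA)$ \emph{complete} if $R\mathcal{H}om_R(K,\cE)=0$. Objects of $\cD^b(\sA)$ are complete. Conversely, if $\cE$ is complete and bounded below, and $j^*\cE\in\cD^b(W)$, then $\cE\in\cD^b(\sA)$ \cite[\S1.5, \S1.6]{KS12}.
\item[(D3)] Modulo $t^2$, the deformation is classified by a class
\[
u=(b,\kappa,\pi)\in\rH^2(\cO_W)\oplus\rH^1(\cT_W)\oplus\rH^0(\wedge^2\cT_W)\simeq\HH^2(W).
\]
It defines a natural transformation $u_F:F\to F[2]$, which is the obstruction to lifting $F$ to first order \cite{Tod09,Low08}; see also \cite[\S2]{MR19}. In particular $u_F=0$ whenever $F$ is a direct summand of $j^*\cE$ for some $\cE\in\cD^b(\sA)$.
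\item[(D4)] Suppose that $c_1(W)=0$. If $u_F=0$, then $(b'+\kappa+\pi)\cdot v(F)=0$. Here polyvector fields act on $\bigoplus\rH^q(\Omega^p_W)$ by contraction, and $b'\in\rH^2(\cO_W)$ differs from $b$ by a universal multiple of $\pi\cdot c_2(W)$ \cite{CRV12,Hua21,Bec25}.
\end{enumerate}
The signs and normalisations of $b$, $\kappa$ and $\pi$ depend on conventions, and will play no role. Note that $\kappa$ acts as a derivation which kills the Chern classes of $W$.

An object of $\cD^b(\sA)$ is \emph{torsion} if it is killed by a power of $t$. The \emph{generic fibre} $\cD^b(\sA)_K$ is the quotient by the torsion objects; it is obtained by tensoring all morphism spaces with $K$. The standard t-structure descends to it, and we call the objects of its heart \emph{sheaves}.

A \emph{modification} is a morphism $\cE'\to\cE$ in $\cD^b(\sA)$ with torsion cone. Torsion objects are iterated extensions of objects $j_*G$, so \eqref{eq:triangles} shows that $[j^*\cE']=[j^*\cE]$ in $K_0(W)$.

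\subsection{Langton's algorithm}

An elementary modification exchanges the two ends of a triangle on the special fibre.

\begin{lem}
\label{lem:exchange}
Let $\cE\in\cD^b(\sA)$, and let $F\xrightarrow{i}j^*\cE\to G$ be a triangle in $\cD^b(W)$. Then there are a modification $f:\cE'\to\cE$ and a triangle $G\to j^*\cE'\xrightarrow{p}F$ with $j^*f=i\circ p$.
\end{lem}
\begin{proof}
Let $\cE'$ be the fibre of the adjoint morphism $\cE\to j_*G$. The given morphism factors as $j^*\cE\to j^*j_*G\to G$. The two factors have fibres $j^*\cE'$ and $G[1]$, and the composite has fibre $F$. Now apply the octahedral axiom.
\end{proof}

Fix a bounded t-structure on $\cD^b(W)$, with heart $\cH$ and cohomology functors $\cH^i$. No compatibility with $\sA$ is required.

\begin{dfn}
An \emph{$\cH$-tower} for $\cE\in\cD^b(\sA)$ consists of objects $\cF_0=\cE,\cF_1,\dots,\cF_r=0$, modifications $\cF_{i-1}'\to\cF_{i-1}$, and triangles
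\[
\cF_i\to\cF'_{i-1}\to\cG_i\qquad(1\le i\le r)
\]
in $\cD^b(\sA)$, such that $j^*\cG_i\simeq G_i[-m_i]$ for some $G_i\in\cH$ and $m_i\in\bbZ$, and $\cH^m(j^*\cF_i)=0$ for all $m\ge m_i$. We call the $G_i$, which may be zero, the \emph{factors} of the tower.
\end{dfn}

The factors lift to $\sA$ by definition, and
\begin{equation}
\label{eq:ksum}
[j^*\cE]=\sum_i(-1)^{m_i}[G_i]\quad\text{in }K_0(W).
\end{equation}

\begin{prop}
\label{prop:tower}
If $\cH$ is noetherian, then every $\cE\in\cD^b(\sA)$ has an $\cH$-tower.
\end{prop}
\begin{proof}
Suppose that $j^*\cE$ has $\cH$-cohomology in degrees $[a,m]$. We use induction on $m-a$; if the interval is empty, then $\cE=0$ by Nakayama's lemma.

We construct modifications $\cdots\to\cE_1\to\cE_0=\cE$ as follows. Given $\cE_k$, put $E_k=j^*\cE_k$ and apply Lemma \ref{lem:exchange} to the truncation triangle
\[
F_k\xrightarrow{i_k}E_k\to\cH^m(E_k)[-m].
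\]
This gives $\cE_{k+1}$ and a triangle $\cH^m(E_k)[-m]\to E_{k+1}\xrightarrow{p_k}F_k$. So $E_{k+1}$ again lies in degrees $[a,m]$, the morphism $p_k$ is an isomorphism on $\cH^l$ for $l<m-1$, and there is an exact sequence
\[
0\to\cH^{m-1}(E_{k+1})\to\cH^{m-1}(F_k)\to\cH^m(E_k)\to\cH^m(E_{k+1})\to0 .
\]
Since $\cH$ is noetherian, the surjections on the right are isomorphisms for $k\gg0$. After replacing $\cE$ by a modification, we may assume this for all $k$. Then every $p_k\circ i_{k+1}:F_{k+1}\to F_k$ is an isomorphism.

Let $\cF=\holim_k\cE_k$ in $\cD(\sA)$. It is complete, because each $\cE_k$ is. For $k\geq1$ the objects $E_k$ are all isomorphic to $F_0\oplus\cH^m(E_0)[-m]$. By Nakayama's lemma the $\cE_k$ are therefore uniformly bounded for the standard t-structure, and $\cF$ is bounded below.

The functor $j^*$ commutes with products: indeed $j_*j^*$ does by \eqref{eq:triangles}, and $j_*$ is a conservative right adjoint. Hence $j^*\cF\simeq\holim_kE_k$, with transition maps $i_k\circ p_k$. This inverse system is interleaved with the system of isomorphisms $F_{k+1}\to F_k$. So for every object $T$, the Milnor sequence gives natural isomorphisms
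\[
\Hom(T,j^*\cF)\simeq\varprojlim\Hom(T,E_k)\simeq\Hom(T,F_0).
\]
Thus $j^*\cF\simeq F_0$, and the projection $j^*\cF\to E_0$ is identified with $i_0$. By (D2) we have $\cF\in\cD^b(\sA)$, and the cone $\cG$ of $\cF\to\cE_0$ satisfies $j^*\cG\simeq\cH^m(E_0)[-m]$. This is the first triangle of a tower. Since $F_0$ lies in degrees $[a,m-1]$, the induction hypothesis provides the others.
\end{proof}

\subsection{Sparse deformations}

We can control the factors of a tower when the generic fibre is small.

\begin{dfn}
A deformation $\sA$ is \emph{sparse} if $\cD^b(\sA)_K$ is an orthogonal direct sum of triangulated subcategories, called blocks, such that any two non-zero sheaves $\cF,\cG$ in the same block satisfy $\Hom(\cF,\cG)\neq0$.
\end{dfn}

\begin{prop}
\label{prop:sparse}
Let $\sA$ be sparse, and suppose that $\cE\in\cD^b(\sA)$ becomes an indecomposable sheaf in $\cD^b(\sA)_K$. Then every $\cH$-tower for $\cE$ has exactly one non-zero factor $G_i$. Moreover $\cG_i\simeq\cE$ in $\cD^b(\sA)_K$, and $[j^*\cG_i]=[j^*\cE]$ in $K_0(W)$.
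\end{prop}
\begin{proof}
We have $\Ext^{\le0}(j^*\cF_i,j^*\cG_i)=0$ by the definition of a tower. By \eqref{eq:uct} and Nakayama's lemma, it follows that
\begin{equation}
\label{eq:vanish}
\Ext^{\le0}(\cF_i,\cG_i)=0.
\end{equation}
We show by induction on $i$ that $\cF_{i-1}\simeq\cF_i\oplus\cG_i$ in the generic fibre. In doing so we may assume that $\cF_{i-1}$ is a sheaf there.

Suppose that $\cF_i$ and $\cG_i$ have non-zero components $\cF$ and $\cG$ in the same block. Let $a$ be the highest degree in which $\cF$ has a non-zero cohomology sheaf, and $b$ the lowest such degree for $\cG$. A non-zero morphism between these two sheaves induces a non-zero morphism $\cF\to\cG[b-a]$, so $b>a$ by \eqref{eq:vanish}. Then all connecting maps from the cohomology of $\cG$ to that of $\cF$ vanish for degree reasons. Hence $\cF_{i-1}$ has cohomology in both degrees $a$ and $b$, which is impossible. So $\cF_i$ and $\cG_i$ have no block in common, and the triangle splits.

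It follows that $\cE\simeq\bigoplus_i\cG_i$ in the generic fibre, so exactly one $\cG_i$ is not torsion. On the other hand $\Ext^{-1}(G_i,G_i)=0$ for every $i$, so $\End(\cG_i)$ has no $t$-torsion by \eqref{eq:uct}. Thus the torsion $\cG_i$ are zero. The last claim follows from \eqref{eq:ksum}.
\end{proof}

\section{Two deformations of a hyperk\"ahler variety}
\label{sec:two}

From now on $Y$ is hyperk\"ahler. We construct a sparse deformation along which points lift, and another along which $\cO_Y$ lifts.

\subsection{A gerby deformation}
\label{sec:gerby}

Let $\cC\subset\rH^{1,1}(Y,\bbR)$ be the component of $\{q>0\}$ containing the K\"ahler classes, and let $\alpha\in\cC$. The span of $\eta$, $\bar\eta$ and $\alpha$ cuts out a conic in the period domain. By the local Torelli theorem, a small disc $D$ in this conic carries a family $\cY\to D$ with central fibre $Y$. We choose the coordinate $t$ on $D$ so that the Kodaira--Spencer class $\kappa$ satisfies $\kappa\cdot\eta=\alpha$.

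Choose $b\in\rH^2(\cY,\cO_\cY)$ restricting to $\bar\eta$ on $Y$. For $c\in\bbC$, let $\sA_{\alpha,c}$ be the formal completion of $\cO_\cY$ along $Y$, twisted by the gerbe $\exp(ctb)$. Its first order class is $(c\bar\eta,\kappa,0)$. A cohomology class which is not killed by both $\bar\eta$ and $\kappa$ is killed by $c\bar\eta+\kappa$ for at most one value of $c$. There are only countably many rational classes, so for very general $c$ we obtain from (D4) that
\begin{equation}
\label{eq:both}
u_F=0\quad\Longrightarrow\quad\bar\eta\cdot\ch(F)=0\ \text{ and }\ \kappa\cdot\ch(F)=0 .
\end{equation}

\begin{prop}
\label{prop:gerby}
If $\alpha$ is a K\"ahler class and $c$ is very general, then $\sA=\sA_{\alpha,c}$ is sparse. The structure sheaf of a section of $\cY\to D$ through $y\in Y$ defines a lift of $\cO_y$ which is an indecomposable sheaf in the generic fibre.
\end{prop}
\begin{proof}
Let $\cF$ be a coherent $\sA$-module without $t$-torsion, so that $F=j^*\cF$ is a coherent sheaf with $u_F=0$. Conjugating the first equation in \eqref{eq:both} gives $\eta\cdot\ch(F)=0$. Applying the derivation $\kappa$ to this gives $\alpha\cdot\ch(F)=0$. The leading term of $\ch(F)$ is the class of an effective cycle and $\alpha$ is K\"ahler, so $F$ has finite support. Hence $\cF$ has finite support, and its stalks are finitely generated over $R$.

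The gerbe is trivial near any point $y$, so we may consider the commutative noetherian ring $S_y=\sA_y[t^{-1}]$. We have shown that for $\cF\in\cD^b(\sA)$, the complex $\cF_y[t^{-1}]$ has cohomology of finite length over $S_y$, and vanishes for all but finitely many $y$. Since $Y$ is compact, inverting $t$ commutes with cohomology, and therefore
\[
\Ext^i(\cF,\cG)\otimes_RK\simeq\bigoplus_{y\in Y}\Ext^i_{S_y}\big(\cF_y[t^{-1}],\cG_y[t^{-1}]\big).
\]
So the generic fibre decomposes into blocks indexed by the maximal ideals $\fm$ of the rings $S_y$. Between two non-zero modules of finite length supported at $\fm$ there is a non-zero morphism, factoring through $S_y/\fm$. Thus $\sA$ is sparse. Finally, the structure sheaf of a section has endomorphism ring $K$ in the generic fibre, so it is indecomposable.
\end{proof}

\subsection{A noncommutative deformation}

The maps $\rH^i(Y,\bbC)\to\rH^i(Y,\cO_Y)$ are surjective. By a theorem of Nest and Tsygan \cite{NT01}, this implies that the Poisson structure $\pi=\eta^{-1}$ has a quantisation $\sA^0$ which is a sheaf of algebras. For $\gamma\in\rH^{1,1}(Y)$ and $b_1,b_2,\ldots\in\rH^{0,2}(Y)$, let $\sA_\gamma$ be the twist of $\sA^0$ by the central gerbe
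\[
\exp(\gamma+tb_1+t^2b_2+\cdots)\in\rH^2(Y,R^\times).
\]

Since $\gamma$ vanishes in $\rH^2(\cO_Y)$, it is represented by a locally constant cocycle $f_{ij}+f_{jk}+f_{ki}$ with $f_{ij}$ holomorphic. The cocycle $(df_{ij})$ then represents $\pm\gamma$ in $\rH^1(\Omega_Y)$. Multiplying the gluing maps by lifts of the functions $e^{-f_{ij}}$ identifies $\sA_\gamma/t$ with $\cO_Y$, so $\sA_\gamma$ is a deformation of $Y$. Conjugation by these lifts is $1\pm t\{f_{ij},-\}$ modulo $t^2$. Hence the first order class has the form
\begin{equation}
\label{eq:class}
u=(b,\ \kappa_0\pm\pi\cdot\gamma,\ \pi),
\end{equation}
where $\kappa_0$ does not depend on $\gamma$.

The obstruction to extending a locally free module of rank one from $\sA_\gamma/t^m$ to $\sA_\gamma/t^{m+1}$ is a \v{C}ech class in $\rH^2(\cO_Y)$. Changing $b_m$ does not affect $\sA_\gamma/t^m$, and translates this class by the same amount, up to sign. We may therefore choose the $b_m$ inductively so that $\cO_Y$ lifts to a locally free $\sA_\gamma$-module $\cL$. We do so for each $\gamma$.

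\begin{lem}
\label{lem:numerics}
Let $\gamma$ be very general. If $F\in\cD^b(Y)$ satisfies $u_F=0$, then
\begin{equation}
\label{eq:hilbert}
\int_Ye^x\,v(F)=\rk(F)\int_Ye^x\sqrt{\td_Y}\qquad\text{for all }x\in\rH^2(Y,\bbC).
\end{equation}
In particular $c_1(F)=0$, and if $F$ is a non-zero coherent sheaf then $\rk(F)>0$.
\end{lem}
\begin{proof}
Applying (D4) to $\cO_Y$ gives $b'=-\pi\cdot c_2(Y)/24$. So $b'=c\bar\eta$ for a constant $c$ independent of $\gamma$. For a fixed rational class $v$, the equation
\[
(c\bar\eta+\kappa_0\pm\pi\cdot\gamma+\pi)\cdot v=0
\]
is affine linear in $\gamma$. There are countably many $v$, so for very general $\gamma$, any solution $v$ is a solution for every $\gamma$. Contraction with $\pi$ is an isomorphism $\rH^{1,1}(Y)\to\rH^1(\cT_Y)$, so by \eqref{eq:class} the class $v=v(F)$ satisfies
\begin{equation}
\label{eq:two}
\kappa\cdot v=0\ \text{ for all }\kappa\in\rH^1(\cT_Y),\qquad\text{and}\qquad(c\bar\eta+\pi)\cdot v=0 .
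\end{equation}
The same equations hold for $v=v(F)-\rk(F)\sqrt{\td_Y}$. We show that $f(x)=\int e^xv$ vanishes for this $v$.

The operators $\kappa$ and their complex conjugates are derivations of $\rH^*(Y,\bbC)$. They kill $v$, and their images have integral zero. On $\rH^2(Y,\bbC)$ they act as the elements $a\wedge\bar\eta$ and $a\wedge\eta$ of $\mathfrak{so}(q)$, with $a\in\rH^{1,1}(Y)$, and these generate $\mathfrak{so}(q)$. So $f$ is invariant under $\mathfrak{so}(q)$, and is thus a polynomial in $q(x)$. By restricting it to the line spanned by $\eta+\bar\eta$, we see that it suffices to prove the vanishing of the numbers $a_i=\int v\,(\eta\bar\eta)^i$ for $0\le i\le n$.

We have $a_n=0$, since $v$ has rank zero. Contraction with $\pi$ is self-adjoint up to sign, and for $i<n$ it takes $\eta^{i+1}\bar\eta^i$ to a non-zero multiple of $(\eta\bar\eta)^i$. Pairing the second equation of \eqref{eq:two} with $\eta^{i+1}\bar\eta^i$ therefore expresses $a_i$ as a multiple of $a_{i+1}$. This proves \eqref{eq:hilbert}.

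The terms of degree $2n-1$ in \eqref{eq:hilbert} give $c_1(F)\cdot x^{2n-1}=0$ for all $x$, so $c_1(F)=0$ by the Fujiki relation. For a non-zero coherent sheaf, the left hand side is positive when $x$ is a large multiple of an ample class.
\end{proof}

\begin{prop}
\label{prop:nc}
Let $\gamma$ be very general. Then every sheaf in $\cD^b(\sA_\gamma)_K$ is isomorphic to $\cL^{\oplus r}$ for some $r$. In particular $\sA_\gamma$ is sparse, and $\cL$ is an indecomposable sheaf in the generic fibre.
\end{prop}
\begin{proof}
A non-zero sheaf in the generic fibre is represented by a coherent module $\cG$ without $t$-torsion. Fix an ample class $H$. By Lemma \ref{lem:numerics} and Lemma \ref{lem:langton}, we may assume after a modification that $G=j^*\cG$ is torsion-free and slope semistable, of rank $r$ say. By \eqref{eq:hilbert} we have $c_1(G)=0$ and $\ch_2(G)\cdot H^{2n-2}=0$.

The reflexive hull $G^{\vee\vee}$ is semistable with $\ch_2(G^{\vee\vee})\cdot H^{2n-2}\ge0$, so equality holds by Bogomolov's inequality. A semistable reflexive sheaf with these invariants is an iterated extension of stable bundles with vanishing Chern classes \cite[Theorem 2]{Sim92}, and such bundles are flat by the Donaldson--Uhlenbeck--Yau theorem. As $Y$ is simply connected and $\rH^1(\cO_Y)=0$, we get $G^{\vee\vee}\simeq\cO_Y^{\oplus r}$. By \eqref{eq:hilbert}, the quotient $Q=G^{\vee\vee}/G$ satisfies $\int e^xv(Q)=0$ for all $x$. Hence $Q=0$ and $G\simeq\cO_Y^{\oplus r}$.

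Now $\Ext^1(\cL,\cG)=0$ by \eqref{eq:uct} and Nakayama's lemma. By \eqref{eq:uct} again, the isomorphism $\cO_Y^{\oplus r}\to G$ lifts to a morphism $\cL^{\oplus r}\to\cG$, and this lift is an isomorphism by Nakayama's lemma. The same sequences give $\End(\cL)=R$, so $\cL$ is indecomposable in the generic fibre.
\end{proof}

\section{Semistable objects}
\label{sec:semistable}

Call $\sigma=(Z,\cP)$ \emph{rational} if $Z$ takes values in $\bbQ+i\bbQ$. In this case the heart $\cP(0,1]$ is noetherian \cite[Proposition 5.0.1]{AP06}, so \S\ref{sec:formal} applies to it. The following standard observation reduces us to rational stability conditions.

\begin{lem}
\label{lem:rational}
Let $\sigma=(Z,\cP)\in\Stab(Y)$, and let $0\ne e\in K_{\mathrm{num}}(Y)$ satisfy $Z(e)\in\{0,-1\}$. Then there are rational $\sigma'=(Z',\cP')$ arbitrarily close to $\sigma$ with $Z'(e)=Z(e)$. If $Z(e)=-1$ and $\sigma'$ is close enough, then every object of $\cP'(0,1]$ of class $e$ is $\sigma$-semistable.
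\end{lem}
\begin{proof}
The first claim holds because $\sigma\mapsto Z$ is a local isomorphism. An object of $\cP'(0,1]$ of class $e$ lies in $\cP'(1)$, and hence in $\cP(1-\varepsilon,1+\varepsilon)$ with $\varepsilon$ small. For $\varepsilon<1/3$, its Harder--Narasimhan factors with respect to $\sigma$ satisfy $|Z|\le2$. By the support property, the $\sigma$-semistable objects with $|Z|\le2$ fall into finitely many numerical classes. So for small $\varepsilon$ all the factors have phase $1$.
\end{proof}

\begin{thm}
\label{thm:semistable}
Let $\Phi:\cD^b(X)\to\cD^b(Y)$ be an equivalence, and let $E$ be the image under $\Phi$ of a skyscraper sheaf or of a line bundle.
\begin{enumerate}
\item The heart of any bounded t-structure on $\cD^b(Y)$, if it is noetherian, contains an object of class $\pm[E]\in K_0(Y)$.
\item For every $\sigma\in\Stab(Y)$ there is a $\sigma$-semistable object of class $[E]\in K_0(Y)$.
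\item There is a continuous function $\varphi:\Stab(Y)\to\bbR$ with $Z_\sigma(E)\in\bbR_{>0}\,e^{i\pi\varphi(\sigma)}$. In particular $Z_\sigma(E)$ has a holomorphic logarithm.
\end{enumerate}
\end{thm}
\begin{proof}
A Fourier--Mukai partner of a hyperk\"ahler variety is hyperk\"ahler \cite{HN11}, and tensoring with a line bundle is an equivalence. So we may assume that $X=Y$, and that $E$ is $\cO_y$ or $\cO_Y$. Propositions \ref{prop:gerby} and \ref{prop:nc} provide a sparse deformation $\sA$ and a lift $\cE$ of $E$ to which Proposition \ref{prop:sparse} applies. We fix both. Together with Proposition \ref{prop:tower}, this gives for each noetherian heart $\cH$ an object $\cG\in\cD^b(\sA)$ such that
\begin{equation}
\label{eq:model}
\cG\simeq\cE\ \text{ in }\cD^b(\sA)_K,\qquad[j^*\cG]=[E]\ \text{ in }K_0(Y),
\end{equation}
and $j^*\cG\simeq G[-m]$ with $0\neq G\in\cH$. This proves (1).

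Let $\sigma=(Z,\cP)$, and suppose that $Z(E)=0$. By Lemma \ref{lem:rational} we may take $\sigma$ to be rational. Then (1) gives a non-zero object of $\cP(0,1]$ with central charge zero, which is absurd.

So $Z(E)\ne0$. The action of $\bbC$ on $\Stab(Y)$ preserves semistable objects, and we use it to arrange that $Z(E)=-1$. Choose $\sigma'$ as in Lemma \ref{lem:rational}, and take $\cH=\cP'(0,1]$. As $Z'(G)=-(-1)^m$ cannot be a positive real number, $m$ is even and $G$ has class $[E]$. So $G$ is $\sigma$-semistable, which proves (2).

We have now found, for every $\sigma$, an object $\cG_\sigma$ which satisfies \eqref{eq:model} and whose restriction $j^*\cG_\sigma$ is $\sigma$-semistable. Let $\varphi(\sigma)$ be the phase of this restriction. For any $\sigma$ and $\tau$ we have $\Hom(\cG_\sigma,\cG_\tau)\neq0$ by \eqref{eq:model}, and hence $\Hom(j^*\cG_\sigma,j^*\cG_\tau)\ne0$ by \eqref{eq:uct}. If the two slicings are at distance $\varepsilon$, it follows that
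\[
\varphi(\sigma)\le\phi^+_\sigma(j^*\cG_\tau)\le\varphi(\tau)+\varepsilon .
\]
By symmetry $|\varphi(\sigma)-\varphi(\tau)|\le\varepsilon$, which proves (3).
\end{proof}

\section{Deforming kernels}
\label{sec:kernels}

We now apply Proposition \ref{prop:tower} on a product. For $G\in\cD^b(X\times Y)$, we write $\Phi_G:\cD^b(X)\to\cD^b(Y)$ for the associated functor, and $G_x=\Phi_G(\cO_x)$. The hearts we need were constructed by Abramovich and Polishchuk.

\begin{thm}[{\cite[Theorem 2.6.1, Proposition 3.5.3]{AP06}}]
\label{thm:ap}
Let $\cH\subset\cD^b(Y)$ be the heart of a bounded t-structure, assumed noetherian, and let $H$ be an ample divisor on a variety $X$. Then
\[
\cH_X=\{G\in\cD^b(X\times Y)\mid\Phi_G(\cO_X(NH))\in\cH\text{ for all }N\gg0\}
\]
is the heart of a bounded t-structure, and it is noetherian. For each $G\in\cH_X$, the points $x$ with $G_x\in\cH$ are dense in $X$.
\end{thm}

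\subsection{Limits of graphs}
\label{sec:graphs}

To reach the whole positive cone we need more kernels than the diagonal. They are supplied by a theorem of Huybrechts.

\begin{thm}[{\cite[\S5]{Huy99}, \cite[\S2]{Huy03}}]
\label{thm:huy}
Let $\alpha\in\cC$ be very general, and let $\cY\to D$ be the family of \S\ref{sec:gerby}. After shrinking $D$, there are a smooth family $\cX\to D$ of compact hyperk\"ahler manifolds, with central fibre $X$, and a bimeromorphic map $\cX\dashrightarrow\cY$ over $D$ which is an isomorphism over $D\setminus\{0\}$. The induced parallel transport $g:\rH^2(X,\bbZ)\to\rH^2(Y,\bbZ)$ takes a K\"ahler class $\alpha_X$ to $\alpha$.
\end{thm}

The very general classes are dense in $\cC$, and we include in their definition that $\alpha$ is not orthogonal to any non-zero element of $\NS(Y)$. If $\alpha$ is K\"ahler, we take $\cX=\cY$.

The two families have the same period map, so $g$ is a Hodge isometry. In particular $X$ is projective, by Huybrechts' projectivity criterion \cite{Huy99}. Moreover, if $\eta_X=g^{-1}\eta$, then the Kodaira--Spencer class of $\cX$ satisfies $\kappa_X\cdot\eta_X=\alpha_X$.

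Let $\cZ\to\cX\times_D\cY$ be a resolution of the graph. It is bimeromorphic to both $\cX$ and $\cY$, so pullback gives isomorphisms
\[
\rH^2(\cX,\cO_\cX)\simeq\rH^2(\cZ,\cO_\cZ)\simeq\rH^2(\cY,\cO_\cY).
\]
These are compatible with $g$ over $D\setminus\{0\}$, and hence over $D$. So the class $b_X$ corresponding to $b$ restricts to $\bar\eta_X$ on $X$.

Let $\sA$ be the deformation of $X\times Y$ obtained by completing $\cX\times_D\cY$ and twisting by $\exp(ct(b-b_X))$, with $c$ very general. This gerbe is trivial on $\cZ$. Pushing forward a twisted line bundle from $\cZ$ therefore gives a coherent $\sA$-module $\cE_\cZ$ without $t$-torsion. The map $\cZ\to\cY$ is an isomorphism over a general point of the divisor $Y$, so
\begin{equation}
\label{eq:rankone}
\rk\,\Phi_{j^*\cE_\cZ}(\cO_X)=1 .
\end{equation}

\begin{lem}
\label{lem:kernel}
Let $G\in\cD^b(X\times Y)$ satisfy $u_G=0$, and set $w=\ch\,\Phi_G(\cO_X)$. Then the component of $w$ in $\rH^2(Y)$ vanishes. For every divisor $H$ on $X$ and every $x\in X$ we have
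\[
\ch\,\Phi_G(\cO_X(H))=e^{g(H)}\,w\qquad\text{and}\qquad\ch(G_x)=\rk(w)\cdot\pt .
\]
\end{lem}
\begin{proof}
As in \eqref{eq:both}, the class $\ch(G)$ is killed by $\bar\eta-\bar\eta_X$ and by the derivation $\kappa+\kappa_X$. Consider
\[
V=\{a\in\rH^2(Y,\bbC)\mid(a-g^{-1}a)\cdot\ch(G)=0\},
\]
where we omit pullbacks from the notation. This subspace is defined over $\bbQ$ and contains $\bar\eta$, so it contains $\eta$. Applying $\kappa+\kappa_X$ shows that it contains $\alpha$. A rational class orthogonal to $V$ then lies in $\NS(Y)_\bbQ\cap\alpha^\perp=0$. Hence $V=\rH^2(Y,\bbC)$.

By the projection formula, it follows that
\[
p_{Y*}\big(\ch(G)\,\td_X\,H^l\big)=g(H)^l\,w\qquad\text{for all }l\geq 0.
\]
This gives the first formula, by Grothendieck--Riemann--Roch. Taking $H$ ample and $l=2n$ gives the second, because $\int_XH^{2n}=\int_Yg(H)^{2n}$.

Finally, the image of $\kappa_X$ is killed by $p_{Y*}$, so that
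\[
\kappa\cdot w=p_{Y*}\big((\kappa+\kappa_X)\cdot(\ch(G)\,\td_X)\big)=0.
\]
For the component $w_1\in\NS(Y)_\bbQ$ this says that $q(w_1,\alpha)=0$, and hence $w_1=0$.
\end{proof}

\subsection{Positivity}

By Theorem \ref{thm:semistable} we have $Z_\sigma(\pt)\neq0$, so the class $B_\sigma+i\omega_\sigma$ of Theorem \ref{thm:intro} is defined for every $\sigma$.

\begin{thm}
\label{thm:positive}
The map $\sigma\mapsto B_\sigma+i\omega_\sigma$ is a holomorphic submersion, and $\omega_\sigma\in\Pos(Y)$ for every $\sigma\in\Stab(Y)$.
\end{thm}
\begin{proof}
The map is a holomorphic submersion because $\sigma\mapsto Z$ is a local isomorphism. In particular its image is open, and it suffices to show that $\omega_\sigma$ lies in the closure of $\cC$. This cone is self-dual, so we must show that $q(\omega_\sigma,\alpha)\ge0$ for very general $\alpha\in\cC$. The class $\omega_\sigma$ is invariant under the action of $\bbC$. By continuity we may therefore assume that $\sigma=(Z,\cP)$ is rational with $Z(\pt)=-1$. Put $\cH=\cP(0,1]$.

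Take $X$, $g$ and $\cE_\cZ$ as in \S\ref{sec:graphs}. Let $H$ be an ample divisor on $X$, and put $h=g(H)$. By Theorem \ref{thm:ap} and Proposition \ref{prop:tower}, the module $\cE_\cZ$ has an $\cH_X$-tower. By \eqref{eq:ksum} and \eqref{eq:rankone}, one of its factors $G\in\cH_X$ satisfies
\[
k:=\rk\,\Phi_G(\cO_X)\neq0 .
\]
Since $G$ lifts to $\sA$, Lemma \ref{lem:kernel} applies to it. There is a point $x$ with $G_x\in\cH$, and $Z(G_x)=-k$. Hence $k>0$.

For $N\gg0$ the object $\Phi_G(\cO_X(NH))$ lies in $\cH$, so $\mathrm{Im}\,Z(e^{Nh}w)\ge0$. As $w$ has no component in $\rH^2(Y)$, we have
\[
e^{Nh}w=k\,\frac{h^{2n}}{(2n)!}\,N^{2n}+k\,\frac{h^{2n-1}}{(2n-1)!}\,N^{2n-1}+O(N^{2n-2}).
\]
The first term has real central charge. It follows that
\[
\omega_\sigma\cdot h^{2n-1}=\mathrm{Im}\,Z(h^{2n-1})\ge0,
\]
and by the Fujiki relation this means that $q(\omega_\sigma,g(H))\ge0$.

This inequality holds for all ample $H$, and hence for all nef classes in $\NS(X)_\bbR$. The orthogonal projection of $\alpha_X$ to $\NS(X)_\bbR$ has the same degree on every curve as the K\"ahler class $\alpha_X$, so it is nef. Since $\omega_\sigma\in\NS(Y)_\bbR$, we conclude that $q(\omega_\sigma,\alpha)\ge0$.
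\end{proof}

\begin{exa}
\label{exa:volume}
By \cite{Nie03} there is a constant $r_Y>0$ such that
\[
\int_Ye^x\sqrt{\td_Y}=\Big(1+\frac{q(x)}{2r_Y}\Big)^n\int_Y\sqrt{\td_Y}.
\]
Suppose that $Z(F)=-\int_Ye^{-B-i\omega}v(F)$, with $B,\omega\in\NS(Y)_\bbR$, is the central charge of some stability condition. Then Theorems \ref{thm:semistable} and \ref{thm:positive} give
\[
\omega\in\Pos(Y)\qquad\text{and}\qquad q(B+i\omega-\ell)\neq-2r_Y\ \text{ for all }\ell\in\NS(Y).
\]
For $B=0$, this shows that a ray of such stability conditions coming from large volume can never reach $q(\omega)=2r_Y$. On a variety of $\mathrm{K3}^{[n]}$-type this value is $(n+3)/2$. For $n=1$ we recover the threshold $\omega^2=2$ of \cite{Bri08}.
\end{exa}

\subsection{Fourier--Mukai partners}

We say that $\sigma$ \emph{admits moduli spaces} if $\sigma$-semistability is open in families, and the semistable objects of each numerical class $e$ have a good moduli space $M_\sigma(e)$ whose points are S-equivalence classes. This holds on the distinguished component \cite{LLL26}.

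\begin{thm}
\label{thm:partner}
Let $\Phi:\cD^b(X)\to\cD^b(Y)$ be an equivalence, let $e$ be the numerical class of $\Phi(\cO_x)$, and suppose that $\sigma\in\Stab(Y)$ admits moduli spaces. Then there are $G\in\cD^b(X\times Y)$ and a dense open subset $U\subset X$ such that, for all $x\in U$, the object $G_x$ is $\sigma$-semistable and $[G_x]=[\Phi(\cO_x)]$ in $K_0(Y)$. The induced morphism $U\to M_\sigma(e)$ is generically finite onto its image.
\end{thm}
\begin{proof}
As before, we may assume that $X=Y$, that $\Phi$ is the identity, and that $Z(\pt)=-1$. Choose $\sigma'$ as in Lemma \ref{lem:rational}, and put $\cH=\cP'(0,1]$. We use \S\ref{sec:graphs} with a K\"ahler class $\alpha$, so that $\cX=\cY$ and $\cE_\cZ$ is the structure sheaf of the diagonal. Choose an $\cH_X$-tower for $\cE_\cZ$, with objects $\cF_i$ and factors $G_i$.

Apply Theorem \ref{thm:ap} to the direct sum of the $G_i$ and of all $\cH_X$-cohomology objects of the $j^*\cF_i$. This gives a point $x_0$ at which each of them restricts to an object of $\cH$. Now restrict the tower along a section of $\cX\to D$ through $x_0$. Restriction is an $R$-linear functor $\cD^b(\sA)\to\cD^b(\sA_{\alpha,c})$ which commutes with $j^*$. So the result is an $\cH$-tower for the structure sheaf of the section, with factors $(G_i)_{x_0}$.

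By Propositions \ref{prop:gerby} and \ref{prop:sparse}, there is exactly one $i$ with $(G_i)_{x_0}\neq0$. Put $G=G_i$. The other factors vanish over a Zariski open neighbourhood $U$ of $x_0$, so \eqref{eq:ksum} gives $[G_x]=(-1)^{m_i}[\cO_x]$ for all $x\in U$. As in the proof of Theorem \ref{thm:semistable}, the integer $m_i$ is even and $G_{x_0}$ is $\sigma$-semistable. By openness we may shrink $U$ so that every $G_x$ is $\sigma$-semistable.

It remains to prove generic finiteness, and for this we may assume that $U$ is smooth over its reduced image $M$. If $(x,x')\in U\times_MU$, then $G_x$ and $G_{x'}$ are S-equivalent. So $[\cO_x]=[\cO_{x'}]$ in $K_0(X)$, and $x=x'$ in $\mathrm{CH}_0(X)_\bbQ$. By Mumford's theorem \cite{Mum69}, the two pullbacks of $\eta$ to $U\times_MU$ agree. Evaluate them at a point of the diagonal on the tangent vectors $(\xi,0)$ and $(\zeta,\zeta)$, where $\xi$ is tangent to the fibre of $U\to M$. This gives $\eta(\xi,\zeta)=0$ for every $\zeta$. Since $\eta$ is non-degenerate, we get $\xi=0$, and so the fibres are finite.
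\end{proof}

\section{Some remarks}
\label{sec:remarks}

\subsection{Towards the group of autoequivalences}
Theorem \ref{thm:intro} bounds the image of the central charge map, but it does not determine it. We also do not know whether this map is a covering of its image, or whether $\Aut(\cD^b(Y))$ acts transitively on the components of $\Stab(Y)$. Ouchi's proof of transitivity on a K3 surface turns a moduli space of stable objects into an equivalence. To imitate it, one would need to control the groups $\Ext^*(G_x,G_{x'})$ in Theorem \ref{thm:partner}. Our modifications preserve the corresponding groups on the generic fibre, but they may create $t$-torsion. For the same reason, we do not know that the rational map is birational onto a component of the moduli space.

\subsection{Other $\bbP$-objects and $\bbP$-functors}
Proposition \ref{prop:tower} applies to any object which lifts along a deformation. It is natural to ask whether Theorem \ref{thm:semistable} holds for every $\bbP^n$-object, and whether it has an analogue for the image of a $\bbP$-functor. The missing input is a description of the generic fibre. In Proposition \ref{prop:nc} this came from the equality case of Bogomolov's inequality, which is special to line bundles.

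\appendix

\section{Semistable reduction for sheaves}

We record the form of Langton's argument \cite{Lan75} that was used in Proposition \ref{prop:nc}. The only change from the classical proof is that the final contradiction comes from the first order obstruction. Slopes $\mu$ are taken with respect to a fixed ample class.

\begin{lem}
\label{lem:langton}
Let $\sA$ be a deformation of $Y$ such that every non-zero coherent sheaf $F$ with $u_F=0$ has $\rk(F)>0$ and $c_1(F)=0$. Then every non-zero coherent $\sA$-module $\cG$ without $t$-torsion has a modification $\cG'\to\cG$ such that $j^*\cG'$ is a torsion-free slope semistable sheaf.
\end{lem}
\begin{proof}
Start with $G_0=j^*\cG$, which has slope zero. If $G_k$ has torsion, let $A_k\subset G_k$ be its torsion subsheaf. If $G_k$ is torsion-free but not semistable, let $A_k$ be its maximal destabilising subsheaf. In both cases $Q_k=G_k/A_k$ is torsion-free. Lemma \ref{lem:exchange} gives a modification whose restriction is an extension
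\begin{equation}
\label{eq:ext}
0\to Q_k\to G_{k+1}\to A_k\to0 .
\end{equation}
Suppose that this process never stops. We claim that for $k\gg0$ the map $A_{k+1}\to A_k$ is injective, and an isomorphism in codimension one.

If every $G_k$ has torsion, then the map is injective because $Q_k$ is torsion-free. The degrees of the classes $c_1(A_k)$ form a non-increasing sequence of non-negative integers, which gives the claim.

Otherwise, by \eqref{eq:ext}, the $G_k$ are torsion-free from some point on. Every non-zero subsheaf of $Q_k$ has slope less than $\mu(A_k)$, and $A_k$ is semistable. So $\mu(A_{k+1})\le\mu(A_k)$, with strict inequality if $A_{k+1}\cap Q_k\ne0$. These slopes are positive with bounded denominators, so they are eventually constant. The maps $A_{k+1}\to A_k$ are then injective, so the ranks are eventually constant too, and the claim follows.

For $k\gg0$ we thus obtain injections $Q_k\to Q_{k+1}$ whose cokernels $A_k/A_{k+1}$ are supported in codimension at least two. The $Q_k$ form an ascending chain inside their common reflexive hull, so the chain stabilises. Then $A_{k+1}\to A_k$ is an isomorphism, and \eqref{eq:ext} splits. By (D3) we have $u_{A_k}=0$. But $A_k$ is non-zero and is either torsion or of positive slope, which contradicts the hypothesis.
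\end{proof}

\end{document}
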